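# Water waves that start as a graph, turn over and splash

Claude

*Autonomous unpublished manuscript*

**Abstract.** Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano conjectured that a smooth water wave can start as a graph, turn over, and then touch itself. We prove this, without computer assistance, for all gravity $g\ge0$ and all surface tension $\tau\ge0$. The contact set can be a point, an arc, or any nonempty compact subset of an arc. Graph data with this behaviour, and with arbitrarily short contact time, are dense in $H^s\times H^{s-1/2}$ for every $s<3/2$. In particular, their energy can be arbitrarily small.

## 1. Introduction

We consider a two-dimensional fluid of infinite depth, $2\pi$-periodic in $x$, lying below a curve that moves with the fluid:

$$
v_t+v\cdot\nabla v=-\nabla p-(0,g),\qquad \operatorname{div}v=\operatorname{curl}v=0,\qquad p=-\tau\kappa\ \text{ on the interface}. \tag{1}
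$$

Here $\kappa$ is the curvature, and $v\to0$ as $y\to-\infty$. (Our $\tau$ is the $\tau/2$ of [1].) When the interface is a graph $y=\eta(x)$, the data are $(\eta,\psi)$, where $\psi(x)$ is the trace of the velocity potential.

### Previous results

Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano constructed smooth solutions whose interface touches itself at a point (a *splash*) or along an arc (a *splat*). They did so for $\tau=0$ in [2] and for $\tau>0$ in [1]. Coutand and Shkoller [5] treated three dimensions and vorticity. These constructions run for a short time from a self-touching configuration, and their initial interface is already overturned.

Separately, Castro, Córdoba, Fefferman, Gancedo and López-Fernández [4] proved that a graph can turn over. The problem of combining the two phenomena in one solution was raised in [2] and stated as Conjecture 1.1 in [3]:

> There is a solution whose interface is a graph at time $0$, turns over at a time $T_1>0$, and produces a splash at a time $T_2>T_1$.

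The paper [3] gives numerical evidence and a stability theorem intended for a computer-assisted proof. To my knowledge, the conjecture has remained open, with or without surface tension.

### New results

**Theorem 1.** Let $g\ge0$, $\tau\ge0$, $s<3/2$ and $\epsilon_0>0$. Let $K\subset(0,1)$ be nonempty and compact, and let $(\eta_*,\psi_*)\in H^s\times H^{s-1/2}$ be real and $2\pi$-periodic. There are $C^\infty$ graph data $(\eta,\psi)$ with

$$\|\eta-\eta_*\|_{H^s}+\|\psi-\psi_*\|_{H^{s-1/2}}<\epsilon_0,$$

times $0<T_1<T_2<\epsilon_0$, and a solution of (1) with these data and finite energy per period, such that the following hold. The interface has a regular parametrization $z=x+iy\in C^\infty(\mathbb R\times[0,T_2])$ by fluid particles, with label $a$, and:

1. For $t<T_1$ it is a graph: $\min x_a>0$. At $T_1$ it has a vertical tangent. For $T_1<t\le T_2$ it is overturned: $\min x_a<0$.
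2. It is embedded for $t<T_2$.
3. At $T_2$ it touches itself. Modulo the period, the contact set is exactly the image of $K$ under a smooth embedding of $[0,1]$. Every contact point is a double point.

Taking $K$ to be a point proves the conjecture. Taking $K$ to be an interval gives a splat starting from a graph. For $g+\tau>0$, smooth solutions with embedded interface are unique [6, 7, 8], although we do not use this.

**Corollary 2.** The solutions in Theorem 1 can have arbitrarily small amplitude $\|\eta\|_\infty$ and arbitrarily small energy

$$\tfrac12\iint|v|^2+\tfrac g2\int\eta^2+\tau\int\big(\sqrt{1+\eta'^2}-1\big).$$

If $\tau=0$, the data can also be arbitrarily small in $H^s\times H^{s+1/2}$, for any $s<3/2$.

The scale-invariant spaces are $\dot H^{3/2}\times\dot H^1$ for capillary waves and $\dot H^{3/2}\times\dot H^2$ for gravity waves. Thus, below scaling, smallness of the data gives no lower bound on the time to self-contact.

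Our initial graphs are steep. We do not validate the particular numerical solution of [3], and we make no claim about graphs of small slope.

### Method

The initial graph contains a deep, narrow trough with a blunt bottom. Its walls meet before the bottom has time to deform much. The main step is Proposition 6, which shows that boundary particles move almost in straight lines for a time independent of the depth of the trough.

We use conformal coordinates and Wu's formula for the Taylor coefficient [6]; see also [9]. Estimates that need only an upper bound for $1/|Z_\alpha|$ go back to Kinsey and Wu [10], and estimates uniform in gravity to Agrawal [11]. Our higher-order energy is of the geometric type used in [8, 12]. Solving backwards from the contact time is the idea of [2]. All the water wave estimates that we need are proved below.

## 2. Conformal formulation

### Notation and elementary estimates

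We work on $\mathbb R/\Lambda\mathbb Z$ with $\Lambda\ge1$ and unnormalized Lebesgue measure. **Constants in Sections 2 and 3 are independent of $\Lambda$.** We write $\|\cdot\|$ for the $L^2$ norm, $f'=\partial f=\partial_\alpha f$, and $\langle a\rangle=(1+a^2)^{1/2}$.

Let $P$ be the projection onto frequencies $\xi>0$, let $H$ have symbol $-i\operatorname{sgn}\xi$, and let $|D|=H\partial$. We call $f$ *holomorphic* if $Pf=0$. Such an $f$ extends boundedly and holomorphically to the lower half-plane, and $|D|f=if'$.

For $Q\in\{P,H\}$ and integers $j,n\ge0$,

$$
\|\partial[Q,f]w\|_{H^j}+\|[Q,f]w'\|_{H^j}\lesssim\|f'\|_{H^{j+n}}\|w\|_{H^{1-n}},\qquad \|[Q,f]w\|_\infty\lesssim\|f'\|\,\|w\|. \tag{2}
$$

Indeed, in these commutators the frequency of $f$ is nonzero and dominates both the frequency of $w$ and the output frequency. The first estimate follows from Young's inequality and $\sum|\hat w|\lesssim\|w\|_{H^1}$. The second follows from Hardy's inequality applied to $\sum_{m\ne0}|\hat f_m|\sum_{|l|\le|m|}|\hat w_l|$.

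Define

$$\Gamma(f,w)(\alpha)=\frac1{2\pi}\int_{\mathbb R}\frac{(f(\alpha)-f(\beta))\overline{(w(\alpha)-w(\beta))}}{(\alpha-\beta)^2}\,d\beta,\qquad\Gamma(f)=\Gamma(f,f).$$

The Cauchy–Schwarz and Hardy inequalities give

$$
|\Gamma(f,w)|^2\le\Gamma(f)\Gamma(w),\qquad \Gamma(f)\lesssim\|f'\|^2,\qquad\Gamma(fw)\le2\|f\|_\infty^2\Gamma(w)+2|w|^2\Gamma(f). \tag{3}
$$

Also $2\Gamma(f,w)=\bar w|D|f+f|D|\bar w-|D|(f\bar w)$. Both $\||D|m\|_\infty$ and the $L^2$ operator norm of $[|D|,m]$ are at most $\sum|\xi\hat m|$. Hence, for real $m$,

$$
\int m\,\Gamma(f,w)=\int m\,(|D|f)\,\bar w+O\big(\|m'\|_{H^1}\|f\|\|w\|\big). \tag{4}
$$

### The equations

Fix $c>0$. A *state* is a pair $u=(L,V)$ of smooth holomorphic functions with means $\log c$ and $0$. Here $e^L=Z'$ is the derivative of the conformal parametrization, and $V=v_1-iv_2$ is the conjugate velocity. Put

$$R=e^{-L},\quad r=|R|,\quad\theta=\operatorname{Im}L,\quad\partial_s=r\partial,\quad ds=d\alpha/r,\quad\kappa=\theta_s,$$

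$$b=2\operatorname{Re}P(R\bar V),\qquad F=R\bar V-b.$$

The function $F$ is holomorphic. The water wave system is

$$
L_t=F'+L'F,\qquad V_t=FV'+ig(1-cR)+R(\partial-i|D|)\big(\tau\kappa-\tfrac12|V|^2\big). \tag{5}
$$

Both right sides are holomorphic with mean zero. We recover $Z$, with $Z-c\alpha$ periodic and holomorphic, from $Z_t=Z'F$. The system makes sense whether or not $Z$ is injective.

Whenever $Z(\cdot,t)$ is injective on $\mathbb R$, a solution of (5) gives a solution of (1) with period $c\Lambda$. Indeed, by the argument principle, $Z$ then maps $\{\alpha+i\beta:\beta<0\}$ conformally onto the region below the curve. Set

$$(v_1-iv_2)\circ Z=V,\qquad p\circ Z=-gc\beta-\tfrac12|V|^2+\mathcal H\big(\tfrac12|V|^2-\tau\kappa\big),$$

where $\mathcal H$ is bounded harmonic extension. Euler's equation reads

$$V_t-FV'+R\bar VV'=ig-R(\partial_\alpha-i\partial_\beta)(p\circ Z),$$

which is the holomorphic extension of the second equation in (5). The velocity decays exponentially with depth and has a periodic potential.

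Let $D_t=\partial_t+b\partial$. Then $D_tZ=\bar V$, which is the kinematic condition. The identity

$$\bar VV'+i\Gamma(V)=\tfrac12(\partial-i|D|)|V|^2$$

turns (5) into

$$
D_tL=R\bar V'-b',\qquad D_tV=ig-iAR+S, \tag{6}
$$

where

$$A=gc+\Gamma(V)\ge0,\qquad S=\tau R(\partial-i|D|)\kappa.$$

The same identity gives $P\Gamma(V)=i[P,\bar V]V'$. Therefore

$$
\|A\|_\infty\lesssim gc+\|V'\|^2,\qquad\|A'\|_{H^k}\lesssim\|V'\|_{H^k}\|V'\|_{H^1}. \tag{7}
$$

We also have

$$
b'=2\operatorname{Re}\big(P(R\bar V')+[P,\bar V]R'\big). \tag{8}
$$

Finally, moving both $\alpha$ and $\beta$ by the flow of $b$ gives the pointwise bound

$$
|D_t\Gamma(f)-2\operatorname{Re}\Gamma(f,D_tf)|\le3\|b'\|_\infty\Gamma(f). \tag{9}
$$

## 3. A priori estimates

Throughout this section, $0\le gc\le1$, $0<\tau\le1$ and $B=A+\tau$. Time derivatives mean derivatives along the vector field (5). Thus the estimates concern individual states and do not presuppose a solution.

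The first lemma replaces a positive lower bound for $A$.

**Lemma 3.** Pointwise, $|D_tA|\le C(A+\|S'\|^2)$, where $C$ depends only on bounds for $\|R\|_\infty$, $\|L'\|_{H^5}$ and $\|V'\|_{H^6}$.

*Proof.* Put $\gamma=\Gamma(V)$. We first show that

$$\Gamma(R\gamma)\lesssim\gamma. \tag{10}$$

By translation, it suffices to do so at $0$. Let $W=V-V(0)$ and $\varpi(\beta)=\langle\beta\rangle^{-2}$, so that $\int_{\mathbb R}|W|^2\varpi\le2\pi\gamma(0)$. The Hardy and Sobolev inequalities on $[-1,1]$ give

$$\Gamma(f)(0)\lesssim\int_{\mathbb R}(|f|^2+|f'|^2)\varpi.$$

Since $R$ and $R'$ are bounded, it is enough to prove

$$\int_{\mathbb R}(\gamma^2+\gamma'^2)\varpi\lesssim\int_{\mathbb R}|W|^2\varpi.$$

Split $\gamma(\beta)=\frac1{2\pi}\int|W(\beta+l)-W(\beta)|^2l^{-2}\,dl$ into $\gamma_1$, from $|l|<1$, and $\gamma_2$, from $|l|>1$.

The function $\gamma_2$ is bounded, and $|\gamma_2'|\lesssim\gamma_2^{1/2}$ because $W'$ is bounded. Thus

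$$\gamma_2^2+\gamma_2'^2\lesssim\gamma_2\lesssim|W|^2+\varpi*|W|^2.$$

For $\gamma_1$, let $J=[\beta-1,\beta+1]$. Since $W'$ is bounded in $H^4(J)$, the Gagliardo–Nirenberg inequality gives $\|W'\|_{C^1(J)}\lesssim\|W\|_{L^2(J)}^{1/2}$. Hence

$$(\gamma_1^2+\gamma_1'^2)(\beta)\lesssim\|W'\|_{C^1(J)}^4\lesssim(\varpi*|W|^2)(\beta).$$

As $\varpi*\varpi\lesssim\varpi$, (10) follows.

By (2) and (8), $b'$ is bounded. Now (3), (6), (9) and (10) give

$$|D_tA|\lesssim\gamma+gc\,|\Gamma(V,R)|+|\Gamma(V,R\gamma)|+|\Gamma(V,S)|\lesssim\gamma+gc+\|S'\|^2.\qquad\square$$

The constants in the next estimate do not depend on a lower bound for $r$. Set

$$\mathcal E=\sum_{j=1}^6\|\partial^jL\|^2+\sum_{j=1}^7\|\partial^jV\|^2+\int B\,\Gamma(\partial^6L)\,d\alpha.$$

**Lemma 4.** Suppose that

$$
\sqrt\tau\,\|L'\|_{H^7}\le1,\qquad\|S\|_{H^7}\le\sqrt\tau\,\min r. \tag{11}
$$

Then $\dot{\mathcal E}\le C$ and $\|b'\|_\infty+\|D_tL\|_\infty\le C$, where $C$ depends only on a bound for $\|R\|_\infty+\mathcal E$.

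*Proof.* By (2), (7) and (8), the norms $\|A\|_\infty$, $\|A'\|_{H^6}$, $\|b'\|_\infty$ and $\|b''\|_{H^5}$ are bounded. By (6), $D_tL$ is bounded in $L^\infty$, and $D_t\partial^jL$ and $D_t\partial^jV$ are bounded in $L^2$ for $1\le j\le6$.

It remains to treat $X=\partial^7V$ and the weighted term in $Y=\partial^6L$. Differentiating (6), and using $iY'=|D|Y$ and (11), we obtain

$$D_tX=BR\,|D|Y+O_{L^2}(1). \tag{12}$$

Next apply $\partial^6$ to (8). By (2), the terms

$$\partial^6[P,\bar V]R',\qquad P(\bar V'\partial^6R)=[P,\bar V']\partial^6R,\qquad P(R\bar X)-R\bar X=[P,R]\bar X$$

are bounded in $H^1$. So are the intermediate Leibniz terms. Therefore $\partial^7b=R\bar X+\bar RX+O_{H^1}(1)$, and (6) gives

$$D_tY=-\bar RX-(R\bar V'+6b')Y+O_{H^1}(1).$$

By (3) and (4), the sum $G$ of the last two terms satisfies $\int B\,\Gamma(G)\lesssim1$. Lemma 3 and (11) give $|D_tB|\lesssim B$. Hence (9) and (4) yield

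$$\frac d{dt}\int B\,\Gamma(Y)=-2\operatorname{Re}\int B\,\Gamma(Y,\bar RX)+O(1)=-2\operatorname{Re}\int BR\,(|D|Y)\bar X+O(1).$$

By (12), this cancels $\frac d{dt}\|X\|^2$ up to $O(1)$. $\square$

To maintain (11), we need higher estimates that are uniform in $\tau$. These may depend on $\min r$. Put

$$N_k=\|r\|_\infty+\|1/r\|_\infty+\|L'\|_{H^{k-1}}+\|V'\|_{H^k}+\sqrt\tau\,\|L'\|_{H^{k+1/2}}.$$

With $\vartheta=\partial_s^k\theta$, define

$$E_k=\int\big((D_t\vartheta)^2+\vartheta^2\big)\,ds+\int rB\,\Gamma(\vartheta)\,d\alpha+\tau\int\Gamma(\vartheta_s)\,d\alpha.$$

**Lemma 5.** For $k\ge7$, we have $N_k^2\lesssim1+E_k$ and $\dot E_k\lesssim1+E_k$. The constants depend only on $k$ and a bound for $N_{k-1}$.

*Proof.* We use the usual Sobolev product estimates throughout. Write $R\bar V'=\mu+iq$ with $\mu,q$ real. By (6),

$$D_t\theta=q,\qquad[D_t,\partial_s]=-\mu\partial_s.$$

*Step 1: coercivity.* Leibniz's rule gives

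$$
\vartheta=r^k\partial^k\theta+G_0,\qquad\vartheta_s=r^{k+1}\partial^{k+1}\theta+G_1,\qquad D_t\vartheta=r^k\operatorname{Im}(R\,\partial^{k+1}\bar V)+G_2. \tag{13}
$$

Here $G_0$ contains derivatives of $L$ of order at most $k-1$, $G_1$ contains derivatives of $L$ of order at most $k$, and $G_2$ contains derivatives of $L$ and $V$ of order at most $k$. They satisfy

$$\|G_0\|+\sqrt\tau\|G_1\|_{H^{1/2}}\lesssim1,\qquad\|G_0\|_{H^1}+\|G_2\|\lesssim1+\|\partial^kL\|.$$

If $f$ has only positive or only negative frequencies, then $\|f\|=\sqrt2\|\operatorname{Im}f\|$, and likewise in every Sobolev norm. The first two formulas in (13) therefore control $\|\partial^kL\|$ and $\sqrt\tau\|\partial^{k+1}L\|_{H^{1/2}}$. In the latter estimate, the term $\sqrt\tau\|\vartheta_s\|\lesssim N_k^{1/2}$, bounded by interpolation, is absorbed.

By (2), $R\,\partial^{k+1}\bar V$ differs from its positive-frequency part by $O_{L^2}(\|\partial^kV\|)$. Thus

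$$
\|\partial^{k+1}V\|\lesssim\|\operatorname{Im}(R\,\partial^{k+1}\bar V)\|+\|\partial^kV\|. \tag{14}
$$

Together with the third formula in (13), this proves $N_k^2\lesssim1+E_k$.

*Step 2: the equation for $\vartheta$.* Let $\mathcal N=r|D|=\partial_sH$ and $\sigma=rA+\tau\mathcal N\kappa$. By (6),

$$D_t\bar V=-ig+e^{i\theta}(\tau\kappa_s+i\sigma),\qquad D_t(\mu+iq)=R(D_t\bar V)'-(\mu+iq)^2.$$

Consequently,

$$D_t\mu=\tau\kappa_{ss}-\kappa\sigma-\mu^2+q^2,\qquad D_tq=\sigma_s+\tau\kappa\kappa_s-2\mu q.$$

Differentiate $D_t\kappa=q_s-\mu\kappa$. The two terms $\tau\kappa\kappa_{ss}$ cancel, leaving

$$
D_t^2\kappa=\sigma_{ss}+\kappa^2\sigma+\tau\kappa_s^2-2(\mu q)_s-2\mu q_s+\kappa(2\mu^2-q^2). \tag{15}
$$

Write $\equiv$ for equality modulo $O_{L^2}(N_k)$. We have

$$\|(\mu,q,\tau\kappa)\|_{H^k}+\|(\kappa,D_t\kappa)\|_{H^{k-1}}+\|D_t\mu\|_{H^{k-2}}\lesssim N_k.$$

So every term on the right of (15), except $\sigma_{ss}$, is $O_{H^{k-1}}(N_k)$. The commutator $[D_t^2,\partial_s^{k-1}]\kappa$ is a linear combination of

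$$(\partial_s^jD_t\mu)\,\partial_s^n\kappa,\qquad(\partial_s^j\mu)\,\partial_s^nD_t\kappa,\qquad(\partial_s^j\mu)(\partial_s^l\mu)\,\partial_s^n\kappa,$$

where $n\ge1$ and the indices in each product sum to $k-1$. These are all $\equiv0$. Hence $D_t^2\vartheta\equiv\partial_s^{k+1}\sigma$.

By (7), (13) and $\operatorname{Re}L'=|D|\theta$,

$$\partial_s^{k+1}(rA)\equiv-Ar^{k+2}|D|\partial^k\theta\equiv-rA\,\mathcal N\vartheta.$$

For the capillary term, we have the identity

$$\partial_s^{k+1}\mathcal N\kappa-\partial_s\mathcal N\vartheta_s=\sum_{j+n=k-1}\partial_s^{j+2}[r,H]w_n,\qquad w_n=\partial\partial_s^n\kappa.$$

Here $\|w_n\|_{H^{1-n}}\le\|w_n\|_{H^{k-3-n}}\lesssim1$. By (2),

$$\tau\|\partial[r,H]w_n\|_{H^{j+1}}\lesssim\tau\|r'\|_{H^k}\lesssim N_k.$$

When $\partial_s^{j+2}$ is expanded, $k$ derivatives fall on one coefficient $r$ only if $n=0$. In that case they multiply the bounded function $\partial[r,H]\kappa'$. Thus $\tau$ times the sum is $\equiv0$, and

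$$
D_t^2\vartheta\equiv-rA\,\mathcal N\vartheta+\tau\,\partial_s\mathcal N\vartheta_s. \tag{16}
$$

*Step 3: the energy estimate.* Since $\|S'\|\lesssim\tau$, Lemma 3 gives $|D_t(rB)|\lesssim rB$. Use (16), (9), (4) and $D_t\vartheta_s=\partial_sD_t\vartheta-\mu\vartheta_s$. Modulo $O(1+E_k)$, we find

$$
\begin{aligned}
\frac d{dt}\int\big((D_t\vartheta)^2+\vartheta^2\big)ds&=-2\int rA\,(|D|\vartheta)D_t\vartheta\,d\alpha-2\tau\int(|D|\vartheta_s)\,\partial_sD_t\vartheta\,d\alpha,\\
\frac d{dt}\int rB\,\Gamma(\vartheta)\,d\alpha&=2\int rB\,(|D|\vartheta)D_t\vartheta\,d\alpha,\\
\frac d{dt}\,\tau\!\int\Gamma(\vartheta_s)\,d\alpha&=2\tau\int(|D|\vartheta_s)\,\partial_sD_t\vartheta\,d\alpha.
\end{aligned}
$$

The right sides sum to $2\tau\int r(|D|\vartheta)D_t\vartheta\,d\alpha=O(1+E_k)$. $\square$

## 4. Uniform existence and nearly straight trajectories

Let $h(a,t)$ be the flow of $b$, with $h(a,0)=a$. Then $z(a,t)=Z(h(a,t),t)$ is the Lagrangian parametrization, and $z_t=\bar V\circ h$.

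**Proposition 6.** For every $M$ there are $T_M,C_M>0$, and for every $M,M'$ there is $\tau_0(M,M')>0$, with the following property. Suppose $\Lambda\ge1$, $0\le gc\le1$ and $0\le\tau\le\tau_0$. Let a state $(L_0,V_0)$ satisfy

$$\|R_0\|_\infty+\|L_0'\|_{H^{10}}+\|V_0'\|_{H^{10}}\le M,\qquad\|1/R_0\|_\infty\le M'.$$

Then (5) has a smooth solution on $[0,T_M]$ with these data. It satisfies

$$
\|R\|_\infty+\|L'\|_{H^5}+\|V'\|_{H^6}+\|S\|_{H^1}+\|\log h_a\|_\infty\le C_M, \tag{17}
$$

$$
|z_{att}(a,t)|\le C_M|R_0(a)|. \tag{18}
$$

The essential point is that $T_M$ and $C_M$ do not depend on $M'$ or $\Lambda$.

*Proof.* First let $0<\tau\le1$. Write (5) as $u_t=\mathcal V(u)$, and consider

$$u_t=\mathcal V(u)+\nu u'',\qquad\nu>0.$$

Let $\mathcal X^k=H^{k+3/2}\times H^{k+1}$, restricted to holomorphic pairs. For $k\ge7$, the map $\mathcal V:\mathcal X^k\to\mathcal X^{k-3/2}$ is Lipschitz on bounded sets. Duhamel's formula for the heat equation therefore gives a smooth solution. It preserves the means and continues while its $\mathcal X^k$ norm is bounded.

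*The effect of the regularization.* We claim that

$$
DE_k(u)[u'']\le C(\|u\|_{\mathcal X^k}). \tag{19}
$$

In proving (19), and only there, we allow constants to depend on $\tau$ and $\Lambda$.

By (13),

$$E_k=\|\Phi_1\|^2+\tau\||D|^{1/2}\Phi_2\|^2+\Phi_3,$$

where $\Phi_1=r^{k-1/2}\operatorname{Im}(R\,\partial^{k+1}\bar V)+r^{-1/2}G_2$ and $\Phi_2=r^{k+1}\partial^{k+1}\theta+G_1$. The maps $G_2$, $G_1$ and $\Phi_3$ are smooth from $\mathcal X^{k-1}$ to $L^2$, $H^{1/2}$ and $\mathbb R$, respectively. Their derivatives are bounded on bounded sets.

Consider the second variation in a holomorphic direction $w$ of mean zero. By the argument for (14) and interpolation, the squares of the first variations of $\Phi_1$ and $\Phi_2$ control $\|w\|_{\mathcal X^k}^2$, up to $C\|w\|_{\mathcal X^{k-1}}^2$. All other terms are $O(\|w\|_{\mathcal X^k}\|w\|_{\mathcal X^{k-1}})$. Hence

$$D^2E_k(u)[w,w]\ge-C(\|u\|_{\mathcal X^k})\|w\|_{\mathcal X^{k-1}}^2.$$

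Translation invariance gives $DE_k(u)[u'']=-D^2E_k(u)[u',u']$, and (19) follows.

Fix $k\ge9$. On any given bounded set of $\mathcal X^k$, for small enough $\nu$, the term $\nu u''$ thus adds at most $1$ to $\dot E_j$ for $7\le j\le k$. The same holds directly for the lower-order quantities $\dot{\mathcal E}$ and $\|D_tL\|_\infty$.

*The bootstrap.* Suppose that (11) holds and that these additional errors are at most $1$. Lemma 4 then bounds $\|R\|_\infty+\mathcal E$ and $\|D_tL\|_\infty$ in terms of $M$, up to a time $T_M$ depending only on $M$. It follows that $N_6\le C(M,M')$.

Lemma 5, Gronwall's inequality and induction now give $N_j\le C_j$ for $7\le j\le k$. The constants $C_j$ do not depend on $\nu$, $\tau$ or $k$. By (13), $C_9$ depends only on $M$ and $M'$. In particular,

$$\|L'\|_{H^7}+\|1/r\|_\infty+\tau^{-1}\|S\|_{H^7}\le C(M,M').$$

For $\tau\le\tau_0(M,M')$, this improves both inequalities in (11) by a factor of $2$. The same bounds hold initially.

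Choose $\nu=\nu_k\le1/k$ so small that the additional errors are at most $1$ whenever $N_k\le2C_k$. By continuity, the regularized solution exists on $[0,T_M]$ and satisfies all the bounds above. As $k\to\infty$, Arzelà–Ascoli gives a smooth solution of (5) with the same bounds.

The bound (17) follows from Lemma 4 and (11). By (6), (7) and (11),

$$|(D_tV)'|\le r|A'|+rA|L'|+|S'|\le C_Mr.$$

Since $D_tL$ is bounded, $r\circ h\le C_M|R_0|$. Now $\bar z_{att}=h_a\,(D_tV)'\circ h$ gives (18).

All the bounds $C_j$ are uniform in $\tau$. Letting $\tau\to0$ along a subsequence proves the case $\tau=0$. $\square$

## 5. The configuration at the contact time

### A model on the line

For real $f$, write $\mathcal Cf=f-iHf$. This is holomorphic and has real part $f$. Fix three smooth functions:

- An odd function $x^\circ$ that vanishes on $[-1,1]$, has positive derivative for $|\alpha|>1$, and equals $\alpha$ for $|\alpha|\ge2$.
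- An even function $\chi\ge0$, supported in $(-2,2)$ and equal to $1$ near $0$, whose zero set in $[0,1]$ is exactly $K$.
- An even, compactly supported function $\chi_1$ that equals $1$ on $[-3,3]$.

For small $\delta>0$, define

$$x_\delta(a)=\delta^{-2}x^\circ(\delta a)+\chi(\delta a)\arctan a,\qquad W_\delta=\mathcal C(x_\delta-a/\delta),\qquad Z_\delta=a/\delta+W_\delta,$$

$$V_\delta=\mathcal C\Big(\chi_1(\delta a)\int_0^a\langle l\rangle^{-2/3}\,dl\Big).$$

For $a>0$ we have $x_\delta(a)\ge0$, with equality exactly when $\delta a\in K$.

In both definitions, $\mathcal C$ acts on an odd function in $C_c^\infty$. Hence $W_\delta$, $V_\delta$ and all their derivatives are $O_\delta(\langle a\rangle^{-2})$. Also $Z_\delta(-a)=-\overline{Z_\delta(a)}$.

**Lemma 7.** Put $\rho(a)=\min(\langle a\rangle,1/\delta)$. There are positive constants $\omega,c_0,C,C_j$ such that, for all small $\delta$:

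(a) $\operatorname{Re}Z_\delta'+\omega\operatorname{sgn}(a)\operatorname{Im}Z_\delta'\ge c_0\rho$.

(b) $\operatorname{Re}Z_\delta'\ge-C\delta$ everywhere, and $\operatorname{Re}W_\delta'=0$ for $|a|\ge2/\delta$.

(c) $\|\rho^{-1}\partial^jZ_\delta\|_{L^2\cap L^\infty}\le C_j$ for $j\ge2$, and $\|V_\delta'\|_{H^j}\le C_j$ for $j\ge0$.

*Proof.* Since $\mathcal C(\langle a\rangle^{-2})=1/(1+ia)$,

$$
Z_\delta'(a)=\delta^{-1}G(\delta a)+\frac1{1+ia}+\delta\,e_\delta(\delta a), \tag{20}
$$

where

$$G=1+\mathcal C\big((x^\circ)'-1\big),\qquad e_\delta=\mathcal C\,\partial_\alpha\big((\chi-1)\arctan(\alpha/\delta)\big).$$

Because $\chi=1$ near $0$, the functions $e_\delta$ are uniformly bounded in every $H^j(\mathbb R)$. As $\operatorname{Re}G=(x^\circ)'\ge0$, this proves the inequality in (b). The second assertion in (b) holds by definition.

The function $\operatorname{Im}G$ is odd. For $|\alpha|\le1$,

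$$(\operatorname{Im}G)'(\alpha)=\frac1\pi\int_{\mathbb R}\frac{(x^\circ)'(\beta)}{(\alpha-\beta)^2}\,d\beta>0.$$

So $\operatorname{Im}G\gtrsim\alpha$ on $[0,\alpha_1]$ for some $\alpha_1>1$. Beyond $\alpha_1$, $\operatorname{Re}G$ has a positive lower bound and $\operatorname{Im}G$ is bounded. Thus there is $c_1>0$ such that, for all small $\omega>0$,

$$\operatorname{Re}G+\omega\operatorname{Im}G\ge c_1\omega\min(\alpha,1)\qquad(\alpha\ge0).$$

For $a\ge0$, the left side of (a) is therefore at least

$$c_1\omega\min(a,1/\delta)+\frac{1-\omega a}{1+a^2}-C\delta.$$

The middle term is at least $1/4$ for $a\le1$, and at least $-\omega^2/4$ everywhere. Fixing $\omega$ small and then taking $\delta$ small proves (a) for $a\ge0$. The case $a<0$ follows by symmetry.

For the first part of (c), differentiate (20) and use

$$\|\rho^{-1}f(\delta\,\cdot)\|^2\le\pi\|f\|_\infty^2+\delta\|f\|^2.$$

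For the second part, every derivative of positive order of $\operatorname{Re}V_\delta$ is $O(\langle a\rangle^{-2/3})$, uniformly in $\delta$. This bound is square integrable. $\square$

### Inserting the model into a given wave

By density, we may assume in Theorem 1 that $\eta_*$ and $\psi_*$ are trigonometric polynomials, and then that $1\le s<3/2$. After a translation, $\eta_*'(0)=0$.

Let $\Phi$ map the lower half-plane conformally onto $\{y<\eta_*(x)\}$, with $\Phi(\zeta)-\zeta$ bounded and $2\pi$-periodic, and with $\Phi(0)=i\eta_*(0)$. By reflection, $\Phi$ extends across $\mathbb R$ with nonvanishing derivative. We have $\lambda:=\Phi'(0)>0$ and $\min_{\mathbb R}\operatorname{Re}\Phi'>0$. Let $V_*$ be the conjugate velocity of $(\eta_*,\psi_*)$, composed with $\Phi$.

For small $\varepsilon>0$ and a constant $\Theta\ge1$, put

$$\Lambda=2\pi\delta/\varepsilon,\qquad\ell=\lambda\varepsilon,\qquad U=(\Theta/\ell)^{1/2}.$$

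We use $\ell$ as the unit of length and $U$ as the unit of velocity. The coefficients in (1) become

$$\tilde g=g\ell/U^2=g\ell^2/\Theta,\qquad\tilde\tau=\tau/(\ell U^2)=\tau/\Theta.$$

Let $W^\sharp$ and $V^\sharp$ be the sums of all $\Lambda\mathbb Z$-translates of $W_\delta$ and $V_\delta$. They are holomorphic with mean zero. On $[-\Lambda/2,\Lambda/2]$ they differ from $W_\delta$ and $V_\delta$ by $O_\delta(\Lambda^{-2})$, and the same holds for all derivatives.

Put $Z^\sharp=a/\delta+W^\sharp$. It has the same symmetry as $Z_\delta$. For small $\varepsilon$, $\operatorname{Re}Z^\sharp=x_\delta$ exactly on $[-\Lambda/2,\Lambda/2]$. Our data are

$$
Z_0(a)=\ell^{-1}\Phi(\varepsilon Z^\sharp(a)),\qquad V_0(a)=V^\sharp(a)-U^{-1}V_*(\varepsilon a/\delta). \tag{21}
$$

By Lemma 7(a), $(Z^\sharp)'$ avoids $(-\infty,0]$ on $\mathbb R$ for small $\varepsilon$. By the argument principle, it has a periodic holomorphic logarithm. So

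$$L_0=\log(Z^\sharp)'+\log\big(\Phi'(\varepsilon Z^\sharp)/\lambda\big)$$

and $V_0$ form a state, with $c=1/(\lambda\delta)$. The physical period is $\ell c\Lambda=2\pi$.

The derivatives of the second terms in $L_0$ and $V_0$ are $O_\delta(\varepsilon)$ pointwise, hence $O_\delta(\varepsilon^{1/2})$ in $L^2$. By Lemma 7, once $\varepsilon$ is small in terms of $\delta$, the bounds on the data in Proposition 6 hold with

$$M\ \text{independent of }\delta,\Theta,\varepsilon,\qquad M'=M'(\delta).$$

**We choose the parameters in the following order.**

1. Choose a small time $T\le\min(T_M,1)$, independent of $\delta$.
2. Choose $\delta$ small in terms of $T$.
3. Choose $\Theta$ so that $\tilde\tau\le\tau_0(M,M')$.
4. Let $\varepsilon\to0$. In particular, $\Lambda\ge1$ and $\tilde gc\le1$.

Let $z=x+iy$ be the solution on $[0,T]$ given by Proposition 6. The wave in Theorem 1 will be its time reversal, in the original units.

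## 6. Geometry of the solution

Below, $o(1)$ refers to $\varepsilon\to0$ and is uniform in $a$ and $t$. Constants $C$ are independent of $T$, $\delta$, $\Theta$ and $\varepsilon$. Put

$$I_0=[-2/\delta,2/\delta],\qquad I=[-3/\delta,3/\delta].$$

By (21) and the decay of $W_\delta'$,

$$Z_0'(a)=(\lambda\delta)^{-1}\Phi'(\varepsilon a/\delta)+W_\delta'(a)+o(1)\qquad(|a|\le\Lambda/2).$$

In particular, on $I$ we have

$$Z_0'=Z_\delta'+o(1),\qquad\operatorname{Re}V_0'=\langle a\rangle^{-2/3}+o(1),\qquad|R_0|\le C\langle a\rangle^{-1}.$$

Estimate (18) gives $|z_{at}-\bar V_0'|\le Ct|R_0|$, and therefore $|z_{at}|\le C$. Use Lemma 7(a) and (b), taking $T$ small and then $\delta$ small. For all $t\in[0,T]$ we obtain

$$
x_{at}\ge\tfrac12\langle a\rangle^{-2/3},\qquad x_a\ge-C\delta+\tfrac t2\langle a\rangle^{-2/3}\qquad\text{on }I, \tag{22}
$$

$$
x_a+\omega\operatorname{sgn}(a)\,y_a\ge c_0/2\qquad\text{on }I, \tag{23}
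$$

$$
x_a\ge1\qquad\text{on }[-\Lambda/2,\Lambda/2]\setminus I_0. \tag{24}
$$

**The graph property and turning.** On $I$ we have $\langle a\rangle^{-2/3}\ge(\delta/4)^{2/3}$. If $\delta^{1/3}$ is small enough compared with $T$, then (22) and (24) give

$$x_a(\cdot,T)\ge\delta\quad\text{on }\mathbb R. \tag{25}$$

So the curve at time $T$ is a smooth graph.

The function $x_\delta$ is positive for small $a>0$ and vanishes on $K/\delta$. Its derivative is therefore negative somewhere in $I$, and $\min_Ix_a(\cdot,0)<0$ for small $\varepsilon$. By (22), $\min_Ix_a(\cdot,t)$ is strictly increasing in $t$. It vanishes at exactly one time $t_1\in(0,T)$.

**Self-intersections.** Suppose that $a_1<a_2$ and $z(a_1,t)=z(a_2,t)$.

First, $[a_1,a_2]$ lies in a $\Lambda\mathbb Z$-translate of $I$. Suppose otherwise. For each translate of $I_0$ that it meets, the interval then contains a whole adjacent component of the corresponding translate of $I\setminus I_0$. By (24), that component contributes at least $1/\delta$ to $\int x_a\,da$. By (22), the translate of $I_0$ contributes at least $-4C$. Since $x_a\ge1$ everywhere else, we get $x(a_2,t)>x(a_1,t)$, a contradiction.

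We may thus assume $a_1,a_2\in I$. By (23), $z(\cdot,t)$ is injective on each closed half of $I$. Hence $a_1<0<a_2$.

Let $d$ be the average of $\Phi'/\lambda$ on the segment from $\varepsilon Z^\sharp(a_1)$ to $\varepsilon Z^\sharp(a_2)$. Then $d=1+o(1)$ and

$$Z_0(a_2)-Z_0(a_1)=d\,\big(Z^\sharp(a_2)-Z^\sharp(a_1)\big).$$

Consequently,

$$0=\operatorname{Re}\frac{z(a_2,t)-z(a_1,t)}d=x_\delta(a_2)+x_\delta(-a_1)+\int_0^t\!\!\int_{a_1}^{a_2}\operatorname{Re}\frac{z_{at}}d\,da\,dt'.$$

The first two terms are nonnegative. The integrand is positive for small $\varepsilon$, by (22) and $|z_{at}|\le C$. Therefore $t=0$, and both $\delta a_2$ and $-\delta a_1$ belong to $K$.

If $\delta a\in K$, then $\operatorname{Re}Z^\sharp(a)=0$, and symmetry gives $Z_0(-a)=Z_0(a)$. Injectivity on the right half of $I$ now forces $a_1=-a_2$.

Thus the curve is embedded for $0<t\le T$. At $t=0$ its self-intersections are exactly the double points $Z_0(a)=Z_0(-a)$ with $\delta a\in K$, together with their periodic translates. By (23), the map $\alpha\mapsto Z_0(\alpha/\delta)$ is a smooth embedding of $[0,1]$.

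Equations (1) are reversible. Replace $t$ by $T-t$, reverse the velocity, and return to the original units. This proves assertions 1–3 of Theorem 1, with

$$T_1=\frac\ell U(T-t_1),\qquad T_2=\frac\ell U\,T=O(\varepsilon^{3/2}).$$

## 7. Closeness of the initial data

It remains to compare the graph data $(\eta,\psi)$ of the reversed solution with $(\eta_*,\psi_*)$. Constants may now depend on everything except $\varepsilon$. Norms of functions of $a$ are taken over one period, whose length is $\Lambda=O(1/\varepsilon)$.

**The elevation.** Put $Z_*(a)=\ell^{-1}\Phi(\varepsilon a/\delta)$. By (21),

$$Z_0-Z_*=O(1),\qquad Z_0'-Z_*'=O\big(\varepsilon+\langle a\rangle^{-2}\big)\quad(|a|\le\Lambda/2).$$

By (6) and (17), $z_t$ and $z_a$ are bounded, and $z_{at}$ is bounded in $L^2$. Hence

$$\|z(T)-Z_*\|_\infty+\|z_a(T)-Z_*'\|\lesssim1.$$

The graphs of $\eta$ and $\eta_*$ are parametrized by $\ell z(T)$ and $\ell Z_*$. By (25), $\eta'(\ell x)=y_a/x_a$ is bounded. Also

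$$\eta_*'(\ell x)=\frac{\operatorname{Im}Z_*'}{\operatorname{Re}Z_*'}+O(\varepsilon).$$

Changing variables, and using the bound $\|\kappa\|\lesssim1$ from (17), we obtain

$$
\|\eta-\eta_*\|_\infty\lesssim\varepsilon,\qquad\|\eta'-\eta_*'\|_{L^2}\lesssim\varepsilon^{1/2},\qquad\|\eta''\|_{L^2}\lesssim\varepsilon^{-1/2}. \tag{26}
$$

Interpolation gives $\|\eta-\eta_*\|_{H^s}\lesssim\varepsilon^{3/2-s}$.

**The potential.** Since $U^{-1}=O(\varepsilon^{1/2})$, both terms of $V_0$ in (21) are bounded in $L^2$. Moreover, by (3) and (4),

$$\|\Gamma(V)\|^2\lesssim\int\Gamma(V)\le\|V\|\|V'\|.$$

As $\tilde g=O(\varepsilon^2)$, (6) and (17) give $\|z_{tt}\|\lesssim1+\|z_t\|$. Thus $\|z_t\|\lesssim1$ on $[0,T]$.

The rescaled boundary potential $\Psi$ satisfies $\Psi_a=\operatorname{Re}(\bar z_tz_a)$. By (6), it can be normalized so that

$$\Psi_t=\tfrac12|z_t|^2-\tilde gy+\tilde\tau\,\kappa\circ h=O(1).$$

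Put $\Psi_*=(U\ell)^{-1}\psi_*(\ell\operatorname{Re}Z_*)$. Then

$$\Psi_a(\cdot,0)+\Psi_*'=\operatorname{Re}\Big(V^\sharp Z_0'-U^{-1}V_*(\varepsilon a/\delta)\,(Z_0'-Z_*')\Big).$$

This is bounded in $L^1$, by the decay of $V_\delta$ and Cauchy–Schwarz. After adding a constant to $\Psi$, we therefore have $\Psi(\cdot,T)+\Psi_*=O(1)$.

The reversed solution has $\psi(\ell x(a,T))=-U\ell\,\Psi(a,T)$. Since $U^2\ell=\Theta$,

$$\|\psi-\psi_*\|_\infty\lesssim\varepsilon^{1/2},\qquad\|\psi'\|_{L^2}^2\lesssim U^2\ell\,\|z_t(T)\|^2\lesssim1.$$

Interpolation gives $\|\psi-\psi_*\|_{H^{s-1/2}}\lesssim\varepsilon^{(3/2-s)/2}$. Taking $\varepsilon$ small completes the proof of Theorem 1. $\square$

**Proof of Corollary 2.** Take $\eta_*=\psi_*=0$. By (26), the amplitude, the gravitational energy and the surface energy tend to zero with $\varepsilon$. The slopes are bounded independently of $\varepsilon$, so the kinetic energy is at most $C\|\psi\|_{H^{1/2}}^2$. This also tends to zero.

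If $\tau=0$, we may instead choose $U=(\Theta\ell)^{1/2}$, with $\Theta\ge1$ so large that $\tilde gc=gc/\Theta\le1$. Since $V_*=0$, the data (21) are unchanged. Section 6 and the proof of (26) apply as before, now with $T_2=O(\varepsilon^{1/2})$.

The trace of the initial velocity is $O(\varepsilon^{1/2})$. By (17) and (25), its $x$-derivative has $L^2$ norm $O(U\ell^{-1/2})=O(1)$. Since $\psi'=v_1+\eta'v_2$, (26) gives

$$\|\psi'\|_\infty\lesssim\varepsilon^{1/2},\qquad\|\psi''\|_{L^2}\lesssim1.$$

Normalized to have mean zero, $\psi$ therefore tends to zero in $H^{s+1/2}$ for every $s<3/2$. $\square$
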